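\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Arbitrarily slow relaxation with hard potentials]{Arbitrarily slow
relaxation for the Boltzmann equation with hard potentials and diffusive walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cutoff Boltzmann equation with hard potentials $0<\gamma<1$ in a
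disc, or equivalently in a straight circular pipe, with Maxwellian diffusion at
the wall. We show that the equilibrium is exponentially stable in
$L^1_vL^\infty_x(\la v\ra)$, but that there is no rate of convergence at all at
the level of mass, energy and entropy. Smooth data with arbitrarily small
relative entropy can keep almost all of it for an arbitrarily long time.
Moreover, there are solutions starting arbitrarily close to equilibrium whose
relative entropy decays more slowly than any prescribed function. This contrasts
with the spatially homogeneous equation, which relaxes at a uniform exponential
rate. The mechanism is a thin sheared beam that shields itself from the gas.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $D$ be the unit disc of $\R^2$ and write velocities as
$v=(\bar v,v_3)\in\R^2\times\R$. A rarefied gas in the pipe $D\times\R$ (or
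$D\times\R/\mathbb Z$) that is uniform along the axis has a distribution
$F(t,x,v)$, $x\in D$, $v\in\R^3$, governed by the Boltzmann equation
\begin{equation}\label{BE}
\partial_tF+\bar v\cdot\nabla_xF=Q(F,F),\qquad F(0)=F_0 .
\end{equation}
The wall has constant temperature and reflects diffusely. With $n(x)$ the
outward normal and $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, this means that for
$x\in\partial D$ and $\bar v\cdot n<0$,
\begin{equation}\label{MD}
F(t,x,v)=\W F(t,x,v):=\sqrt{2\pi}\,\mu(v)\int_{\bar v_*\cdot n>0}
F(t,x,v_*)\,(\bar v_*\cdot n)\,dv_* .
\end{equation}
The collision operator is $Q(F,F)=Q^+(F,F)-F\nu[F]$, where
\[
Q^+(f,g)=\int_{\R^3\times\mathbb S^2}B\,f(v')g(v'_*)\,dv_*d\sigma,\qquad
\nu[g]=\int_{\R^3\times\mathbb S^2}B\,g(v_*)\,dv_*d\sigma ,
\]
and $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$.

Mass is conserved, and we normalise it to be $\pi=|D|$. The equilibrium is then
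$\mu$, and the Lyapunov functional given by the $H$-theorem is the relative
entropy
\[
H(F)=\int_{D\times\R^3}\Big(F\log\frac F\mu-F+\mu\Big)\,dxdv .
\]
The question of this paper is whether $H(F(t))$ decays at a rate controlled by
the physical quantities alone, at least near equilibrium. For hard potentials
with $0<\gamma<1$ we prove that it does not.

\subsection{Notations and assumptions}

\textbf{The collision kernel.} Throughout,
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma\,b\Big(\frac{v-v_*}{|v-v_*|}\cdot\sigma\Big),\qquad 0<\gamma<1,
\end{equation}
where $b$ is bounded, continuous and positive on $(-1,1)$. Apart from the
endpoints $\gamma=0,1$, this is the class of kernels used in \cite{Br}. We may
take $b$ even without changing $Q(F,F)$; then $Q^+$ is symmetric. The size of
$b$ is arbitrary, so the radius of the disc and the total mass play no role.

\smallskip
\textbf{Function spaces.} Let $\la v\ra=(1+|v|^2)^{1/2}$. For a function
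$\varphi(t,x,v)$ and a time interval $J$ we set
\[
\varphi^\sharp(v)=\operatorname*{ess\,sup}_{J\times D}|\varphi(\cdot,\cdot,v)|,
\qquad [\varphi]_{k,J}=\int_{\R^3}\la v\ra^k\varphi^\sharp\,dv .
\]
We omit $J$ when it is clear. For a function of $(x,v)$, $[\cdot]_k$ is the norm
of $L^1_vL^\infty_x(\la v\ra^k)$. The symbol $\|\cdot\|_{L^1}$ is reserved for
$L^1(D\times\R^3)$. We write $\T=\partial_t+\bar v\cdot\nabla_x$. Finally,
$\I_Jq(v)$ is the essential supremum of $\int|q(t,x+t\bar v,v)|\,dt$ over all
characteristic segments with velocity $v$ contained in $J\times D$. Pointwise
statements hold almost everywhere.

\subsection{Goals, strategy and comparison with previous studies}

Exponential stability of the Maxwellian in a bounded domain was proved by Guo
\cite{Gu} in $L^\infty_{x,v}$ with a Gaussian weight. Esposito, Guo, Kim and
Marra \cite{EGKM} gave a constructive proof for diffusive walls in dimensions
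one to three. Gualdani, Mischler and Mouhot \cite{GMM} enlarged the space to
$L^1_vL^\infty_x(\la v\ra^k)$, $k>2$, for hard spheres on the torus. Briant
\cite{Br} carried this programme to bounded domains, with polynomial and
stretched exponential weights in $L^\infty_{x,v}$. Duan and Wang \cite{DW}
allowed large amplitudes, with a smallness condition depending on the amplitude.
Far from equilibrium, rates are known under a priori bounds on the solution
\cite{DV,HJKLP,Le}. All these results use a bound that is uniform in $x$.

The natural end point of such enlargements is the class of data with finite
mass, energy and entropy. Global renormalized solutions exist in this class
\cite{DL,Mi}, although they need not be unique \cite{OA}. Their convergence to
equilibrium is obtained by compactness, without a rate \cite{AN}; see \cite{Vi}
for a discussion.

For the spatially homogeneous equation with hard potentials the end point has
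been reached. Convergence is exponential, with constants depending only on mass
and energy (Mouhot \cite{Mo}, Lu and Mouhot \cite{LM}), even though the linear
inequality between entropy and entropy production is false \cite{BC}. Slow
convergence is known for Maxwellian molecules \cite{Bo,CL} and for soft
potentials \cite{CCL}, where energy can be stored in a small mass of fast
particles. That does not work for $\gamma>0$, since fast particles then collide
more often than the others. To our knowledge, arbitrarily slow relaxation has
not been exhibited for a hard potential.

We borrow the idea of storing energy in fast particles, and we use the space
variable to protect them. Consider a beam parallel to the axis, with speed of
order $U\gg1$, width $w\sim U^{-2}$ and density $L/w$, where $L$ is large but
fixed. Its mass is of order $Lw$, and its energy does not tend to zero. Three
facts make it long-lived.
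\begin{enumerate}
\item It is \emph{opaque} to the ambient gas, with optical depth $LU^\gamma$. It
is therefore consumed only at the rate, of order $w$, at which ambient particles
reach it. Its lifetime is of order $L$, instead of $U^{-\gamma}$.
\item It is \emph{transparent} to the products of these collisions. They have
speed of order $U$ and see an optical depth $LU^{\gamma-1}\ll1$, so they fly to
the wall.
\item It is \emph{sheared}: it consists of many thin disjoint lanes with
different axial velocities. In an unsheared beam, a slow recoil particle would
be trapped and would start a cascade. Here it meets the other lanes at a high
relative speed and is expelled.
\end{enumerate}
We prove that such a beam can be added to a given global solution, that it
survives as long as we wish, and that it then disappears and leaves the solution
in the perturbative regime. The construction can thus be repeated indefinitely.

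Two tools come from earlier work. The stability theorem uses the splitting
method of \cite{GMM,Br}. The use of one-dimensional projections of the collision
sphere is familiar from the theory in one space dimension \cite{BCP}.

\subsection{Organisation of the article}

Section \ref{sec:main} states the results. Section \ref{sec:prelim} contains the
estimates along characteristics and the local Cauchy theory. Section
\ref{sec:stab} proves stability in $L^1_vL^\infty_x(\la v\ra)$. The beam is
constructed and analysed in Section \ref{sec:beam}, and the theorems on slow
relaxation are deduced in Section \ref{sec:proofs}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}\label{sec:main}

\subsection{Background on solutions and on the linearized equation}

\begin{defi}
A \emph{solution} is a function $F\ge0$ that satisfies \eqref{BE} along almost
every characteristic and satisfies \eqref{MD}. We require that $F$, $F\nu[F]$
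and the boundary flux $F|\bar v\cdot n|$ be integrable on bounded time
intervals. The solution is \emph{strong} if $[F]_{2,J}<\infty$ for every compact
subinterval $J$ of its interval of existence. A datum is \emph{admissible} if it
has mass $\pi$ and is of the form $c\mu+\varphi$, with $c>0$ and
$0\le\varphi\in C_c^\infty(D\times\R^3)$.
\end{defi}

A solution in this sense is in particular a renormalized solution. By the
\emph{entropy inequality} we mean
\begin{equation}\label{Hthm}
H(F(t))+\frac14\int_0^t\!\!\int B\,(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}
\,d\sigma dv_*dvdxdt'\le H(F_0).
\end{equation}

Let $\nu=\nu[\mu]$, which is comparable to $\la v\ra^\gamma$, and let
$Ku=2Q^+(\mu,u)-\mu\nu[u]$. We use the following theorem of
\cite[Section 7]{EGKM}, which covers planar domains with velocities in $\R^3$
(see also \cite{Gu}). Put
$\|u\|_Y=\|\la v\ra^5\mu^{-1/2}u\|_{L^\infty_{x,v}}$.

\begin{theorem}[\cite{EGKM}]\label{th:linear}
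The equation $\T u+\nu u=Ku$ with boundary condition \eqref{MD} defines a mass
preserving semigroup $e^{t\mathcal L}$ on $Y$. There are $C,\lambda_0>0$ such
that
\[
\Big\|e^{t\mathcal L}u_0-\frac\mu\pi\int u_0\,dxdv\Big\|_Y
\le Ce^{-\lambda_0t}\|u_0\|_Y .
\]
\end{theorem}

\subsection{Main theorems}

The first theorem concerns smooth data. It excludes every uniform decay
estimate.

\begin{theorem}\label{th:uniform}
Assume \eqref{kernel}. Let $h,T>0$ and $\eps\in(0,1)$. There is an admissible
datum $F_0$ whose unique strong solution is global, converges exponentially to
$\mu$ in $L^1_vL^\infty_x(\la v\ra)$, and satisfies for all $t\in[0,T]$
\[
(1-\eps)h\le H(F(t))\le(1+\eps)h,\qquad
\|F(t)-\mu\|_{L^1}\ge(1-\eps)\|F_0-\mu\|_{L^1}.
\]
\end{theorem}

The second theorem shows that a single solution can relax as slowly as desired.

\begin{theorem}\label{th:slow}
Assume \eqref{kernel}. Let $s\ge2$, $h>0$, and let $\omega(t)$ be any positive
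function tending to $0$ as $t\to\infty$. There is a datum $F_0\ge0$ of mass
$\pi$ with
\[
H(F_0)+\|\la v\ra^s(F_0-\mu)\|_{L^1}\le h,
\]
and a global solution $F$ with this datum, conserving mass and satisfying
\eqref{Hthm}, such that
\[
\|\la v\ra^s(F(t)-\mu)\|_{L^1}\ge\omega(t)\quad\text{for all large }t .
\]
If $s=2$, then also $H(F(t))\ge\omega(t)$ for all large $t$.
\end{theorem}

The last theorem is the positive counterpart. It is also a step in the proof of
the other two.

\begin{theorem}\label{th:stab}
Assume \eqref{kernel}. There are $\eps_*,\lambda,C>0$ with the following
property. If $F_0\ge0$ has mass $\pi$, $[F_0]_2<\infty$ and
$[F_0-\mu]_1\le\eps_*$, then the strong solution is global and
\[
\big[e^{\lambda t}(F-\mu)\big]_{1,[0,\infty)}\le C\,[F_0-\mu]_1 .
\]
\end{theorem}

\begin{remark}
We comment on the scope of these statements.
\begin{itemize}
\item Smallness in $L^1_vL^\infty_x$ with the weight $\la v\ra$ gives
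exponential decay. Smallness in $L^1_{x,v}$, with any polynomial weight and
together with small entropy, gives no rate in that norm. So the velocity weights
of \cite{GMM,Br} can be lowered in this geometry, but the uniformity in $x$
cannot be dropped.
\item The slow quantities in Theorem \ref{th:slow} are the entropy and the
weighted distance. We claim no lower bound there for the unweighted $L^1$
distance, and no uniqueness for $F$.
\item Hard spheres are not covered, because $LU^{\gamma-1}$ is not small when
$\gamma=1$. The proof also needs a straight line that avoids the wall, and a
wall that absorbs the collision products. It does not apply as it stands to
bounded domains of $\R^3$ or to the torus.
\end{itemize}
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries: collisions along characteristics}\label{sec:prelim}

\subsection{Estimates on the gain term}

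Given $v,v_*$, put $r=|v-v_*|$ and
$\E[\psi(v')]=\frac1{4\pi}\int_{\mathbb S^2}\psi(v')\,d\sigma$. The
pre-postcollisional change of variables gives, for non-negative functions of the
velocity,
\begin{equation}\label{weak}
\int Q^+(f,g)\,\psi\,dv\le C\iint f(v)g(v_*)\,r^\gamma\,\E[\psi(v')]\,dvdv_* .
\end{equation}
For any unit vector $e$, the number $v'\cdot e$ is uniformly distributed on an
interval of length $r$. Since $\min(t,y)\le t^{1-\theta}y^\theta$, it follows
that for $0<\theta<1$ and $t,a>0$,
\begin{equation}\label{sphere}
\E\big[|v'\cdot e|^{-\theta}\big]\le C_\theta r^{-\theta},\qquad
\E\Big[\min\Big(t,\frac a{|v'\cdot e|}\Big)\Big]
\le C_\theta\,t^{1-\theta}a^\theta r^{-\theta}.
\end{equation}

Let $e(v)$ be a unit vector of the plane orthogonal to $\bar v$. We say that
$g(t,x,v)$ is \emph{$w$-thin} if it vanishes whenever $|x\cdot e(v)|>2w$.

\begin{lemma}\label{lem:bil}
For $k\ge0$ and any bounded interval $J$,
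\begin{equation}\label{bil}
[\I_JQ^+(f,g)]_k\le C_k|J|^{1-\gamma}\big([f]_k[g]_0+[f]_0[g]_k\big).
\end{equation}
If $g$ is $w$-thin, the right-hand side may be multiplied by $w^\gamma$.
Moreover,
\begin{equation}\label{loss}
[\I_J(f\nu[g])]_1\le C|J|\,[f]_2[g]_1 .
\end{equation}
\end{lemma}

\begin{proof}
A characteristic with velocity $v$ spends a time at most $\min(|J|,2/|v_1|)$ in
$J\times D$. Apply \eqref{weak}, then \eqref{sphere} with $\theta=\gamma$, and
use $\la v'\ra^k\le C_k(\la v\ra^k+\la v_*\ra^k)$. This proves \eqref{bil}.

If $g$ is $w$-thin, the same characteristic spends a time at most
$\min(|J|,4w/|v\cdot e(v'_*)|)$ in the strip carrying $g(\cdot,\cdot,v'_*)$.
After the change of variables this becomes $\min(|J|,4w/|v'\cdot e(v_*)|)$. The
vector $e(v_*)$ does not depend on $\sigma$, so \eqref{sphere} applies again.
The bound \eqref{loss} follows from $r^\gamma\le C\la v\ra\la v_*\ra$.
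\end{proof}

\subsection{Damped transport with Maxwellian diffusion}

\begin{lemma}\label{lem:lin}
There is $\tau_0>0$ such that the following holds when $J=[t_0,t_1]$ has length
at most $\tau_0$. Let $\Sigma(t,x,v)\ge0$. The problem
\[
\T\varphi+\Sigma\varphi=q,\qquad \varphi(t_0)=\varphi_0,\qquad
\varphi=\W\varphi+\alpha(t,x)\mu\ \text{ for incoming velocities},
\]
has a unique solution with $[\varphi]_{1,J}<\infty$, provided the right-hand
side of \eqref{linest} is finite for $k=1$. It is non-negative if the data are,
and for $k\ge1$,
\begin{equation}\label{linest}
[\varphi]_{k,J}\le C_k\big([\varphi_0]_k+[\I_Jq]_k+\|\alpha\|_\infty\big).
\end{equation}
\end{lemma}

\begin{proof}
Write the incoming trace as $\beta(t,x)\mu(v)$. Along characteristics,
$|\varphi|\le\varphi_0^\sharp+\I_Jq+\|\beta\|_\infty\mu$. The last term is
present only if the characteristic left the wall after time $t_0$. At a point of
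$\partial D$, the outgoing velocities whose chord is travelled in a time less
than $\tau_0$ have measure at most $1/2$ for the probability
$\sqrt{2\pi}\mu\,(\bar v\cdot n)_+dv$, if $\tau_0$ is small. The boundary
condition is thus a fixed point equation for $\beta$ in $L^\infty$. Its linear
part is positive with norm at most $1/2$. Its source is bounded by
$\|\alpha\|_\infty+C[\varphi_0]_1+C[\I_Jq]_1$.
\end{proof}

We record a consequence, which replaces continuity in bootstrap arguments.
Suppose that $\varphi$ solves such a problem on a neighbourhood of $[0,t]$, and
that $[\I_Jq]_1\to0$ as $|J|\to0$. Then, as $t'\downarrow t$,
\begin{equation}\label{jump}
[\varphi]_{1,[0,t']}\le C\big([\varphi]_{1,[0,t]}
+\|\alpha\|_{L^\infty([t,t']\times\partial D)}\big)+o(1),
\end{equation}
where $[\varphi]_{1,[0,0]}$ means $[\varphi(0)]_1$. Also
$t\mapsto[\varphi]_{1,[0,t]}$ is left-continuous for $t>0$, by monotone
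convergence.

\subsection{Local Cauchy theory}

\begin{prop}\label{prop:local}
If $F_0\ge0$ and $[F_0]_2<\infty$, there is a unique maximal strong solution on
an interval $[0,T_{\max})$. It conserves mass. If $T_{\max}<\infty$, then
$[F]_{0,[0,T_{\max})}=\infty$. If $F_0$ is admissible, then \eqref{Hthm} holds,
and on every compact interval $J\subset[0,T_{\max})$,
\begin{equation}\label{planes}
\sup_{|e|=1}\int\la v\ra^2\,|v\cdot e|^{-\gamma}F^\sharp(v)\,dv<\infty .
\end{equation}
\end{prop}

\begin{proof}
Consider the scheme $\T F^{n+1}+\nu[F^n]F^{n+1}=Q^+(F^n,F^n)$, with datum $F_0$
and condition \eqref{MD}. Lemmas \ref{lem:bil} and \ref{lem:lin} give
\[
[F^{n+1}]_{k,J}\le C_k[F_0]_k+C_k|J|^{1-\gamma}[F^n]_{0,J}[F^n]_{k,J}.
\]
The differences $d^n=F^n-F^{n-1}$ satisfy
\[
\T d^{n+1}+\nu[F^n]d^{n+1}=Q^+(F^n+F^{n-1},d^n)-F^n\nu[d^n].
\]
On a short interval the scheme is therefore bounded for $[\cdot]_2$ and
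contracts for $[\cdot]_1$. The same two estimates give uniqueness, and they show
that $[F]_k$ stays finite as long as $[F]_0$ does. Mass is conserved because all
the terms are integrable.

Let $F_0$ be admissible. On $[0,t]$ we have
$F^\sharp\le F_0^\sharp+C_t\mu+t\,Q^+(F^\sharp,F^\sharp)$. So \eqref{planes}
follows from \eqref{weak} and \eqref{sphere} with $\theta=\gamma$.

For \eqref{Hthm}, let $F_n$ solve the problem with kernel $\min(B,n)$. The
estimates above are uniform in $n$, and the difference estimate gives
$[F_n-F]_{1,J}\to0$ on compact intervals. For the truncated kernel the gain term
is at most $Cn\|F_n\|_\infty[F_n]_0$. (By symmetry, restrict to
$(v-v_*)\cdot\sigma\ge0$, where $v_*\mapsto v'_*$ has Jacobian at least $1/8$.)
Hence $F_n$ is bounded. It has finite moments of all orders, and
$F_n\ge ce^{-C_nt}\mu$ by comparison. The usual computation of the $H$-theorem
is thus justified for $F_n$, the wall term having the right sign by Jensen's
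inequality. Fatou's lemma gives \eqref{Hthm}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Perturbative theory in $L^1_vL^\infty_x(\la v\ra)$}\label{sec:stab}

This section proves Theorem \ref{th:stab}. Fix
$0<\lambda\le\frac12\min(\lambda_0,\inf\nu)$. The integral of
$e^{-(\nu-\lambda)t}$ along a characteristic segment in $D$, starting at $t=0$,
is at most
\[
\tau_\nu(v)=\min\big(2/|\bar v|,\ 2/\nu(v)\big).
\]
Note that $\tau_\nu\le C|v_1|^{-\theta}$ for every $\theta\in[0,1]$.

\begin{lemma}\label{lem:split}
One can write $K=K_1+K_2$, where $K_1$ has a non-negative kernel and
\[
[\tau_\nu K_1\varphi]_1\le\tfrac12[\varphi]_1,\qquad
|K_2\varphi|\le C\la v\ra\mu\,[\varphi]_1 .
\]
\end{lemma}

\begin{proof}
Write $2Q^+(\mu,\varphi)(v)=\int k(v,z)\varphi(z)\,dz$. Carleman's
representation gives
\[
k(v,z)\le\frac C{|v-z|}\int_{v+(v-z)^\perp}\mu(y)\,|y-z|^{\gamma-1}\,dy
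\le\frac C{|v-z|}\,e^{-\frac12(|v|-2|z|)_+^2}.
\]
Let $K_1$ have kernel $k-\min(k,n)\one_{|v|\le n}$. The bound on $K_2$ is then
clear for each $n$. Take $\theta\in(\gamma,1)$. By \eqref{weak} and
\eqref{sphere},
\[
\int k(v,z)\tau_\nu(v)\la v\ra\,dv\le C\la z\ra^{1+\gamma-\theta},
\]
which is at most $\la z\ra/2$ for $|z|$ large. For $z$ in a bounded set, the
pointwise bound on $k$ shows that the corresponding integral for the kernel of
$K_1$ tends to zero uniformly as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stab}]
Let $u=F-\mu$ and $t_*<T_{\max}$. Put
$N(\varphi)=[e^{\lambda t}\varphi]_{1,[0,t_*]}$. We split $u=u_1+u_2+u_3$.

\emph{Step 1.} Let $u_1$ solve
\[
\T u_1+\nu u_1=K_1u_1+Q^+(u,u)-u\nu[u],\qquad u_1(0)=u(0),
\]
with zero incoming data. It exists by Lemma \ref{lem:split}. To bound
$Q^+(u,u)$, use $\tau_\nu\le C|v_1|^{-\gamma}$ and \eqref{sphere}. To bound the
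last term, use $\tau_\nu\,\nu[\varphi]\le C[\varphi]_1$. This gives
\[
N(u_1)\le2[u(0)]_1+CN(u)^2 .
\]

\emph{Step 2.} Let $u_2$ solve $\T u_2+\nu u_2=0$, $u_2(0)=0$, with incoming
trace $\W u_2+\W u_1$. Write this trace as $e^{-\lambda t}\beta(t,x)\mu$. Then
$\beta$ solves a fixed point equation in $L^\infty$ whose source is bounded by
$CN(u_1)$. The linear part has norm at most the mean of
$e^{-(\nu-\lambda)t_b}$ for $\sqrt{2\pi}\mu(\bar v\cdot n)_+dv$, where $t_b$ is
the time needed to travel the chord. This mean is less than $1$ and does not
depend on the boundary point. Hence $|u_2|\le CN(u_1)e^{-\lambda t}\mu$.

\emph{Step 3.} The remainder $u_3$ satisfies \eqref{MD}, vanishes at $t=0$, and
solves
\[
\T u_3+\nu u_3=Ku_3+q,\qquad q=Ku_2+K_2u_1,\qquad
\|q(t)\|_Y\le CN(u_1)e^{-\lambda t}.
\]
Solutions of this linear problem with $[\cdot]_1$ finite are unique, by Lemmas
\ref{lem:bil} and \ref{lem:lin}. So
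$u_3(t)=\int_0^te^{(t-t')\mathcal L}q(t')\,dt'$. Since $u$ has zero mass, the
mass of $u_3(t)$ is the opposite of that of $u_1(t)+u_2(t)$. Theorem
\ref{th:linear} now gives $\|u_3(t)\|_Y\le CN(u_1)e^{-\lambda t}$.

\emph{Conclusion.} We have $N(u)\le C[u(0)]_1+CN(u)^2$ for every
$t_*<T_{\max}$. The equation $\T u+\nu[F]u=Q^+(F+\mu,u)-\mu\nu[u]$ and
\eqref{jump} show that $N(u)$, as a function of $t_*$, jumps by at most a fixed
factor. If $\eps_*$ is small, it follows that $N(u)\le2C[u(0)]_1$ for all $t_*$.
Proposition \ref{prop:local} then gives $T_{\max}=\infty$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{System of equations for a beam in a gas}\label{sec:beam}

We call a global strong solution $F$ \emph{relaxing} if its datum is admissible
and $[F-\mu]_{1,[t,\infty)}=O(e^{-\lambda t})$. The equilibrium $\mu$ is an
example. The next proposition is the core of the paper.

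\begin{prop}\label{prop:beam}
Let $\bar F$ be a relaxing solution, and let $s\ge2$, $h,T>0$, $\eps\in(0,1)$.
For every sufficiently large $U$ there is $0\le G_0\in C_c^\infty(D\times\R^3)$,
supported in $\{U/2\le|v|\le3U\}$, with
\[
\int G_0|v|^s\,dxdv=h,\qquad \log\|G_0\|_\infty\le C\log U,
\]
and with the following properties. Let $m_0=\int G_0\,dxdv$. The datum
$F_0=(1-m_0/\pi)\bar F_0+G_0$ generates a relaxing solution $F$, and:
\begin{enumerate}
\item[(i)] For $t\le T$ we have $F(t)\ge G(t)\ge0$, where $G(t)$ is supported in
$\{U/2\le|v|\le3U\}$ and
\[
\int G(t)\,dxdv\ge(1-\eps)m_0,\qquad\int G(t)|v|^s\,dxdv\ge(1-\eps)h .
\]
\item[(ii)] As $U\to\infty$,
\[
\sup_{t\le T}\|F-\bar F\|_{L^1}
+\int_0^T\big\|(F-\bar F)\,\nu[F+\bar F]\big\|_{L^1}dt
+\int_0^T\!\!\int_{\partial D\times\R^3}|F-\bar F|\,|\bar v\cdot n|\to0 .
\]
\end{enumerate}
\end{prop}

The proof uses two more parameters, a column density $L\ge1$ and a final time
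$T'\ge T$. We fix $L$ in Subsection \ref{sub:survival} and then $T'$ in
Subsection \ref{sub:extinction}, both independently of $U$. In this section $C$
and $c$ depend only on $b,\gamma,s$. The constants implicit in $\lesssim$ may
also depend on $\bar F,h,L,T'$, but not on $U$. The notation $o(1)$ refers to
$U\to\infty$.

\subsection{Decomposition of the equation and toolbox}

Set
\[
w=\frac h{LU^s},\quad \rho=\frac Lw,\quad
M=\big\lceil U^{(s+2)/\gamma}\big\rceil,\quad a=\frac wM,\quad
\delta=\big(MU^{2s+4}\big)^{-1/\gamma}.
\]
The cross-section of the beam is the rectangle $E=[-w,w]\times[0,w]$. For
$1\le j\le M$, its $j$-th lane and the velocity of that lane are
\[
E_j=[-w,w]\times[(j-1)a,ja],\qquad V_j=\big(0,0,U(1+j/M)\big).
\]
Fix smooth probability densities $\chi$, supported in
$(-\frac12,\frac12)\times(\frac14,\frac34)$, and $\zeta$, supported in the unit
ball of $\R^3$. Define
\[
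G_0=\rho_0\sum_{j=1}^M\chi\Big(\frac{x_1}w,\frac{x_2}a-j+1\Big)\,
\delta^{-3}\zeta\Big(\frac{v-V_j}\delta\Big),
\]
with $\rho_0$ chosen so that $\int G_0|v|^s=h$. Then
\begin{equation}\label{sizes}
cLw\le m_0\le CLw,\qquad c\rho\le\rho_0\le C\rho .
\end{equation}

Let $F$ be the maximal strong solution with datum $F_0$, and let
$\T_F=\T+\nu[F]$. For $t\le T'$, $t<T_{\max}$, we define three functions by
integration along characteristics, with zero incoming data:
\begin{align*}
\T_FG&=0, & G(0)&=G_0 &&\text{(the beam)},\\
\T_FP&=2Q^+(G,R), & P(0)&=0 &&\text{(the spray)},\\
\T_FS&=\bar F\,\nu[G], & S(0)&=0 &&\text{(the shadow)}.
\end{align*}
Here $R=F-G\ge0$.

For large $U$ we have $\delta T'\le a/4$. So each lane of $G$ stays in its own
rectangle $E_j$, and
\begin{equation}\label{Gamma}
0\le G\le\sum_j\one_{E_j}(x)\,\Gamma_j(v),\qquad
\Gamma_j=C\rho\,\delta^{-3}\one_{|v-V_j|\le\delta},\qquad
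\int\Gamma_j\,dv\le C\rho .
\end{equation}
The lanes do not overlap, so the beam hardly collides with itself:
\begin{equation}\label{GG}
[Q^+(G,G)]_1\le CM\rho^2\delta^\gamma U=o(1),\qquad
\nu[G]\le C\rho\delta^\gamma=o(1)\ \text{ on }\{G>0\}.
\end{equation}

The \emph{ambient gas} $A=R-P$ satisfies
\begin{equation}\label{eqA}
\T_FA=Q^+(R,R)+Q^+(G,G),\qquad A(0)=(1-m_0/\pi)\bar F_0,
\end{equation}
with incoming trace $\W R$. In particular $A\ge0$. The functions $P$ and $S$
vanish unless the backward characteristic has met $E$, so they are $w$-thin.
Since $\nu[F]\ge\nu[G]$, we have $0\le S\le\bar F^\sharp$.

Finally, set
\[
p=P-S,\qquad f=A-\bar F+S,\qquad\text{so that}\qquad F=\bar F+G+p+f .
\]
Because $\T_F\bar F=Q^+(\bar F,\bar F)+\bar F\nu[G+p+f]$, the error $f$ solves
\begin{equation}\label{eqf}
\T_Ff=Q^+(2\bar F+f,f)-\bar F\nu[f]+q_U,\qquad f(0)=-\frac{m_0}\pi\bar F_0,
\end{equation}
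with incoming trace $\W f+\W p$, where
\[
q_U=Q^+(2\bar F+2f+p,\,p)-\bar F\nu[p]+Q^+(G,G).
\]

We now express the transparency of the beam. A particle with velocity $v$ spends
a time at most
\[
\tau(v)=\min\big(T',a/|v_2|\big)
\]
in any given lane before it reaches the wall. For functions of $v$, define
\[
\Pi\varphi=2\tau\sum_jQ^+(\Gamma_j,\varphi),\qquad
|\varphi|_U=\int\Big(1+\frac{|v|}U\Big)|\varphi|\,dv .
\]
Let
\[
\eta=\tfrac14\min(\gamma,1-\gamma),\qquad\kappa=U^{\gamma-1+\eta}=o(1).
\]
Fix $\theta\in(\gamma,1)$ so close to $1$ that
$\big(s+\frac{s+2}\gamma+1\big)(1-\theta)\le\eta$. Since $\rho Ma=L$,
\begin{equation}\label{kappa}
\rho M\,a^\theta\,U^{\gamma-\theta}
=L\,(U/a)^{1-\theta}\,U^{\gamma-1}\lesssim\kappa .
\end{equation}

\begin{lemma}\label{lem:Pi}
We have $|\Pi\varphi|_U\lesssim\kappa\,|\varphi|_U$.
\end{lemma}

\begin{proof}
If $|v_*-V_j|\le\delta$, then $|v'|\le|v|+3U$. By \eqref{weak} it is therefore
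enough to prove that, for every $v$,
\[
\rho\sum_j\ \sup_{|v_*-V_j|\le\delta}r^\gamma\,\E[\tau(v')]\lesssim\kappa .
\]
Put $d_j=|v_3-U(1+j/M)|$. At most five indices satisfy $d_j\le2U/M$. For these
we use \eqref{sphere} with exponent $\gamma$, which gives a contribution
$\lesssim\rho a^\gamma\lesssim U^{-2}$.

For the other indices $r\ge d_j/2$, because $\delta\le U/M$. We use
\eqref{sphere} with exponent $\theta$. As $-1<\gamma-\theta<0$, their
contribution is
\[
\lesssim\rho a^\theta\sum_{i=1}^M\Big(\frac{iU}M\Big)^{\gamma-\theta}
\lesssim\rho a^\theta M\,U^{\gamma-\theta}\lesssim\kappa. \qedhere
\]
\end{proof}

\subsection{Existence up to time $T'$}

\begin{lemma}\label{lem:apriori}
For large $U$ we have $T_{\max}>T'$, and on $[0,T']$,
\begin{equation}\label{apriori}
[f]_1=o(1),\qquad|P^\sharp|_U\lesssim\kappa,\qquad
\sup_{[0,T']\times\partial D}\int(P+S)(\bar v\cdot n)_+\,dv=o(1).
\end{equation}
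\end{lemma}

\begin{proof}
We work on $[0,t]$, with $t\le T'$ and $t<T_{\max}$. Put $X=1+[f]_{1,[0,t]}$,
which is finite because $|f|\le F+2\bar F^\sharp$.

\emph{Step 1: the spray.} We have $A\le\bar F+|f|$. By \eqref{Gamma}, also
$P^\sharp\le\Pi A^\sharp+\Pi P^\sharp$. Since $P\le F$, the norm $|P^\sharp|_U$
is finite, and Lemma \ref{lem:Pi} gives
\begin{equation}\label{pbounds}
|P^\sharp|_U\lesssim\kappa X,\qquad
|R^\sharp|_U+[p]_0\lesssim X,\qquad[p]_1\lesssim\kappa UX=U^{\gamma+\eta}X .
\end{equation}

\emph{Step 2: the flux at the wall.} Fix $y\in\partial D$. If $S(t,y,v)\neq0$,
then $|\bar v\cdot y^\perp|\le2w|\bar v|$. By \eqref{planes} for $\bar F$,
\[
\int S\,(\bar v\cdot n)_+dv\le\int\bar F^\sharp\,|\bar v|\,
\Big(\frac{2w|\bar v|}{|\bar v\cdot y^\perp|}\Big)^\gamma dv\lesssim w^\gamma .
\]

For $\xi\in\mathbb S^1$, let $\ell_j(\xi)\le3w$ be the length of
$E_j\cap(y-\R_+\xi)$. In polar coordinates,
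$\int_{\mathbb S^1}\ell_j=\int_{E_j}|x-y|^{-1}dx\le Caw$. Integrating the
equation of $P$ gives
\[
\int P\,(\bar v\cdot n)_+dv\le2\sum_j\int Q^+(\Gamma_j,R^\sharp)(v)\,
\ell_j(\bar v/|\bar v|)\,dv .
\]
Consider a collision with $|v_*-V_j|\le\delta$ and $r\ge\delta$. Then
$|\bar v'|\le|\bar v_*|+r\le2r$. So if $\bar v'$ lies in a given sector of angle
$\phi$, then $|v'\cdot e|\le2\phi r$ for a fixed unit vector $e$. This has
probability at most $4\phi$. Thus $\bar v'/|\bar v'|$ has density at most $4$,
and $\E[\ell_j]\le Caw$. If $r<\delta$, we simply use
$r^\gamma\ell_j\le3w\delta^\gamma$. By \eqref{weak},
\[
\int P\,(\bar v\cdot n)_+dv\lesssim
M\rho\,\big(awU^\gamma+w\delta^\gamma\big)|R^\sharp|_U
\lesssim\big(LwU^\gamma+o(1)\big)X=o(1)X .
\]

\emph{Step 3: the source $q_U$.} The function $p$ is $w$-thin. Lemma
\ref{lem:bil} and \eqref{pbounds} give
\[
\big[\I\,Q^+(2\bar F+2f+p,p)\big]_1\lesssim w^\gamma U^{\gamma+\eta}X^2 .
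\]
Bounding the time spent in a strip as in Lemma \ref{lem:bil}, and using
\eqref{planes}, we also get
\[
\big[\I(\bar F\nu[p])\big]_1\lesssim w^\gamma\iint\la v\ra^2\bar F^\sharp(v)\,
|v\cdot e(v_*)|^{-\gamma}\la v_*\ra p^\sharp(v_*)\,dvdv_*
\lesssim w^\gamma U^{\gamma+\eta}X .
\]
Now $w^\gamma U^{\gamma+\eta}\lesssim U^{\eta-\gamma}=o(1)$. Together with
\eqref{GG}, this gives $[\I q_U]_1=o(1)X^2$.

\emph{Step 4: conclusion.} Apply Lemma \ref{lem:lin} to \eqref{eqf} on a
subinterval $J=[t_0,t_1]$ of length at most $\tau_0$. We obtain
\[
[f]_{1,J}\le C[f(t_0)]_1+C_*|J|^{1-\gamma}X\,[f]_{1,J}+o(1)X^2,
\]
where $C_*$ does not depend on $U$. If $X\le2$, we iterate over a number of
subintervals that is independent of $U$. This gives $[f]_{1,[0,t]}=o(1)$,
uniformly in $t$. By \eqref{jump} and Step 2, the bound $X\le2$ then persists
slightly beyond $t$, provided $U$ is large. It holds near $t=0$ for the same
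reason. Hence it holds on all of $[0,T']\cap[0,T_{\max})$.

In particular $[F]_0\le CM\rho+|R^\sharp|_U$ is bounded on that interval.
Proposition \ref{prop:local} gives $T_{\max}>T'$, and Steps 1 and 2 give
\eqref{apriori}.
\end{proof}

Lemma \ref{lem:apriori} implies part (ii) of Proposition \ref{prop:beam}.
Indeed, $p(t,\cdot,v)$ is supported in a set of area $O(w)$, so
$\|F-\bar F\|_{L^1}\lesssim m_0+w+[f]_0$. For the second term in (ii), expand
$F-\bar F=G+p+f$ and $F+\bar F=G+p+f+2\bar F$, and use
$r^\gamma\le C(\la v\ra+\la v_*\ra)$ where needed. The products containing $G$
contribute $\lesssim m_0U^\gamma$. The other products containing $p$ contribute
$\lesssim w\kappa U$. The remaining ones contribute $\lesssim[f]_1$. All three
bounds tend to zero. The boundary term tends to zero by \eqref{apriori}.

\subsection{Survival of the beam}\label{sub:survival}

Let $m(t)=\int G(t)\,dxdv$. Let $\bar N=1+[\bar F]_{1,[0,\infty)}$, so that
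$[A]_1\le\bar N$ for large $U$.

\begin{lemma}\label{lem:survival}
We have $m_0-m(T)\le\big(CT\bar N/L+o(1)\big)m_0$.
\end{lemma}

\begin{proof}
For $Z\in\{G,A,P\}$, let $\mathcal N_Z=\int_0^T\!\int Z\nu[G]\,dxdvdt$ be the
number of collisions between $Z$ and the beam. Then
$m_0-m(T)=\mathcal N_G+\mathcal N_A+\mathcal N_P$. By \eqref{GG},
$\mathcal N_G=o(1)m_0$.

\emph{Step 1: the ambient gas.} Integrate \eqref{eqA} over
$[0,T]\times E\times\R^3$. The number $\mathcal N_A$ is at most the sum of the
flux of $A$ entering $E$, the initial mass of $A$ in $E$, and the mass of $A$
created in $E$. The perimeter of $E$ is $6w$, so the flux is at most
$6wT\bar N$. By \eqref{GG} and \eqref{pbounds}, the other two terms are
$\lesssim w^2\kappa U=o(w)$. Hence
\begin{equation}\label{NA}
\mathcal N_A\le7wT\bar N\le C\,(T\bar N/L)\,m_0 .
\end{equation}

\emph{Step 2: the spray.} For a function $Z\ge0$, put
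$e_Z(v)=2\int_0^T\!\int_DQ^+(G,Z)\,dxdt$, and let $\psi=\tau e_R$. Each emitted
particle spends a time at most $\tau(v)$ in a given lane. Therefore
\begin{equation}\label{occupation}
\int_0^T\!\!\int_{E_j}P\,dxdt\le\psi(v)\qquad\text{for every }j .
\end{equation}
With \eqref{Gamma} this gives $\tau e_P\le\Pi\psi$, and so
$\psi\le\tau e_A+\Pi\psi$. The norm $|\psi|_U$ is finite because
$[F]_2<\infty$. By Lemma \ref{lem:Pi}, $|\psi|_U\le2|\tau e_A|_U$.

Split $A=A_1+A_2$ with $A_1=A\one_{|v|\le U/2}$. In a collision between $A_1$
and the beam, $r\ge U/4$ and $|v'|\le4U$. So \eqref{weak} and \eqref{sphere}
give
\[
|\tau e_{A_1}|_U\lesssim a^\theta U^{-\theta}\,\mathcal N_A .
\]
For $A_2$ we use $|E_j|=2aw$, Lemma \ref{lem:Pi} and
$|A_2^\sharp|_U\le C\bar N/U$:
\[
|\tau e_{A_2}|_U\le2awT\,|\Pi A_2^\sharp|_U\lesssim aw\kappa/U .
\]
Finally, by \eqref{occupation}, \eqref{kappa} and $\rho Ma=L$,
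\[
\mathcal N_P\le\sum_j\int\psi\,\nu[\Gamma_j]\,dv\lesssim\rho MU^\gamma|\psi|_U
\lesssim\kappa\,\mathcal N_A+\kappa\,U^{\gamma-1}Lw=o(1)\,m_0. \qedhere
\]
\end{proof}

The mass $m(t)$ is non-increasing, and each velocity of the beam only loses
particles. So for $t\le T$,
\[
h-\int G(t)|v|^s\le(3U)^s\big(m_0-m(T)\big),\qquad\text{while}\qquad
m_0\le(2/U)^sh .
\]
We now fix $L$ so large that $6^sCT\bar N/L\le\eps/2$, with $C$ as in Lemma
\ref{lem:survival}. This proves part (i) of Proposition \ref{prop:beam}.

\subsection{Extinction of the beam and global existence}\label{sub:extinction}

It remains to show that $F$ is relaxing. The point is that the beam disappears
within a time that does not depend on $U$.

Let $\V=\{1\le|\bar v|\le2,\ |v_3|\le1\}$. Fix $\eps_0\le\eps_*/2$ with
$\eps_0\le\frac1{32}|\V|\min_\V\mu$. Choose $t_1$ such that
$[\bar F-\mu]_{1,[t_1,\infty)}\le\eps_0$. By \eqref{apriori} and Chebyshev's
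inequality, for large $U$ there is a set $\V'\subset\V$ with
$|\V'|\ge\frac34|\V|$ such that
\begin{equation}\label{good}
|\bar F-\mu|+|f|\le\mu/4\qquad\text{on }[t_1,T']\times D\times\V' .
\end{equation}

For $v\in\V$, the frequency $\nu[G]$ lies between $cU^\gamma g$ and
$CU^\gamma g$, where $g=\int G\,dv\le C\rho$. Moreover
\[
\int_\V g(t-t',x-t'\bar v)\,dv\le C\min\big(\rho,\,m(t-t')/t'^2\big).
\]
Define $z(t)=U^\gamma\sqrt{\rho\,m(t)}$. Integrating in $t'$ and using that $m$
is non-increasing, we get for $0\le t_0\le t$ and every $x$
\begin{equation}\label{depth}
\int_\V\int_0^{t-t_0}\nu[G](t-t',x-t'\bar v,v)\,dt'dv\le Cz(t_0).
\end{equation}
Here $G$ is extended by zero outside $D$.

\begin{lemma}\label{lem:erosion}
There is a constant $C_1\ge1$, depending only on $b,\gamma,s$, such that the
following holds for large $U$. If $t\ge t_1$ and
$\Delta=C_1U^{-\gamma}(1+z(t))$ satisfies $t+\Delta\le T'$, then
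$m(t+\Delta)\le m(t)/4$.
\end{lemma}

\begin{proof}
Note that $\Delta\ge12w$. Consider the characteristics with velocity in $\V'$
that enter $E$ during $[t,t+\Delta-3w]$. We equip them with the flux measure
$d\varpi=|\bar v\cdot n_E|\,dS\,dt\,dv$ on $\partial E$. They cross $E$ in a
time at most $3w$. Let $Y$ be the integral of $\nu[G]$ along the crossing.

At the entry point $S=0$, because $E$ is convex. So $A=\bar F+f\ge c$ there, by
\eqref{good}. The integral of $\nu[R]$ along the crossing is
$\lesssim w\kappa U=o(1)$. By \eqref{eqA}, the integral of $A\nu[G]$ along the
crossing is therefore at least $c(1-e^{-Y})\ge cY/(1+Y)$. The Cauchy--Schwarz
inequality gives
\[
m(t)\ge m(t)-m(t+\Delta)\ge c\int\frac Y{1+Y}\,d\varpi
\ge c\,\frac{\big(\int Y\,d\varpi\big)^2}{\int(Y+Y^2)\,d\varpi}.
\]

Suppose that $m(t+\Delta)>m(t)/4$. Our characteristics cover
$[t+3w,t+\Delta-3w]\times E\times\V'$ and stay in $[t,t+\Delta]$. Hence
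\[
cU^\gamma\Delta\,m(t)\le\int Y\,d\varpi\le CU^\gamma\Delta\,m(t).
\]
Next, $Y^2$ is twice the integral along the crossing of $\nu[G]$ times the part
of $Y$ already accumulated. By \eqref{depth},
\[
\int Y^2d\varpi\le CU^\gamma\Delta\,m(t)\,z(t).
\]
It follows that $m(t)\ge cU^\gamma\Delta\,m(t)/(1+z(t))=cC_1m(t)$. This is false
if $C_1$ is large, unless $m(t)=0$, in which case there is nothing to prove.
\end{proof}

Each application of the lemma at least halves $z$. By \eqref{sizes},
$z(t_1)\le CLU^\gamma$. After $O(\log U)$ steps we reach $z\le1/U$. The time
needed is at most $C_2L+O(U^{-\gamma}\log U)$, where $C_2$ depends only on
$b,\gamma,s$. We now fix
\[
t_2=t_1+C_2L+1,\qquad T'=t_2+3+T_0,
\]
where $T_0\ge\max(1,T)$ is chosen below in terms of $\bar N$ only. Then
$z(t_2)\le1/U$ for large $U$.

Let $t\in[t_2+2,T']$ and $x\in D$. A backward characteristic with velocity in
$\V$ reaches the wall within time $2$. For $v\in\V'$, the shadow $S(t,x,v)$ is
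thus at most $\frac54\mu$ times the integral of $\nu[G]$ along that
characteristic. By \eqref{depth}, this integral is at most $1/5$ except for a
set of velocities of measure $O(1/U)$. So $A=\bar F+f-S\ge\mu/2$ on a subset of
$\V$ of measure at least $|\V|/2$. Consequently
\begin{equation}\label{damping}
\nu[F]\ge\nu[A]\ge\nu_0\la v\ra^\gamma\qquad
\text{on }[t_2+2,T']\times D\times\R^3,
\end{equation}
where $\nu_0>0$ depends only on the kernel.

Put $J=[t_2+3,T']$. By \eqref{Gamma} and \eqref{damping},
$[G]_{1,J}\le CM\rho U\,e^{-\nu_0(U/2)^\gamma}$, which is smaller than any power
of $1/U$. By Lemma \ref{lem:bil}, the sources of $P$ and $S$ on $J$ then
contribute $o(1)$ to $[P(T')]_1$ and $[S(T')]_1$. What is already present at
time $t_2+3$ is damped according to \eqref{damping}. Therefore
\begin{align*}
[P(T')]_1&\le\int\la v\ra e^{-\nu_0\la v\ra^\gamma}P^\sharp\,dv+o(1)
\le C[P]_0+o(1)=o(1),\\
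[S(T')]_1&\le e^{-\nu_0T_0}\bar N+o(1).
\end{align*}
Choose $T_0$ so that $e^{-\nu_0T_0}\bar N\le\eps_*/4$. Since
$F=\bar F+G+P-S+f$, we get for large $U$
\[
[F(T')-\mu]_1\le\eps_0+\eps_*/4+o(1)\le\eps_* .
\]
Theorem \ref{th:stab}, applied from time $T'$, shows that $F$ is relaxing. The
proof of Proposition \ref{prop:beam} is complete. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Slow relaxation for the full Boltzmann equation}\label{sec:proofs}

We need two estimates on the entropy. The datum of Proposition \ref{prop:beam}
is a convex combination of $\bar F_0$ and $\pi G_0/m_0$. Since $m_0$ is
comparable to $hU^{-s}$, convexity of $H$ gives
\begin{equation}\label{Hup}
H(F_0)\le H(\bar F_0)+\int G_0\log\frac{\pi G_0}{m_0\mu}
\le H(\bar F_0)+\frac12\int G_0|v|^2+O(U^{-s}\log U).
\end{equation}
In the other direction, we have $y\phi\le(y\log y-y+1)+e^\phi$ for $y\ge0$. So
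for $0<c<1/2$ and any $F\ge0$,
\begin{equation}\label{Hlow}
H(F)\ge c\int_{|v|\ge U/2}F|v|^2\,dxdv-\pi\int_{|v|\ge U/2}\mu\,e^{c|v|^2}dv .
\end{equation}

\subsection{Absence of a uniform rate}

\begin{proof}[Proof of Theorem \ref{th:uniform}]
Apply Proposition \ref{prop:beam} with $\bar F=\mu$, $s=2$, and with $2h$ and
$\eps/3$ in place of $h$ and $\eps$. By \eqref{Hthm} and \eqref{Hup},
$H(F(t))\le h+o(1)$. By (i) and \eqref{Hlow} with $2c=1-\eps/3$, we have
$H(F(t))\ge(1-\eps/3)^2h-o(1)$ for $t\le T$.

Next, $\|F_0-\mu\|_{L^1}\le2m_0$. Since $F(t)$ and $\mu$ have the same mass, for
$t\le T$,
\[
\|F(t)-\mu\|_{L^1}=2\int(F(t)-\mu)_+
\ge2(1-\eps/3)m_0-2\pi\int_{|v|\ge U/2}\mu\,dv .
\]
The last integral is $o(m_0)$. It remains to take $U$ large.
\end{proof}

\subsection{A solution with arbitrarily slow decay}

\begin{proof}[Proof of Theorem \ref{th:slow}]
For $n\ge1$ let $h_n=2^{-n}h/3$. Choose $0<T_0<T_1<\cdots\to\infty$ such that
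$\omega(t)\le h_n/16$ for $t\ge T_{n-1}$.

Start from $F^0=\mu$. Given the relaxing solution $F^{n-1}$, let $F^n$ be
provided by Proposition \ref{prop:beam} with parameters $s$, $h_n$, $T_n$ and
$\eps=1/4$. We take the speed $U_n\ge2$ so large that the following four
conditions hold.
\begin{enumerate}
\item[(a)] The quantity in (ii), on $[0,T_n]$, is at most $2^{-n}$. It is also
at most $2^{-n}h_j(3U_j)^{-s}/8$ for every $j<n$.
\item[(b)] $\|\la v\ra^s(F_0^n-F_0^{n-1})\|_{L^1}\le2h_n$ and
$H(F_0^n)\le H(F_0^{n-1})+h_n$. The second bound is possible by \eqref{Hup}.
\item[(c)] $\pi\int_{|v|\ge U_n/2}\mu\,(|v|^s+e^{|v|^2/4})\,dv\le h_n/16$.
\item[(d)] The mass of the $n$-th beam is at most $2^{-n}$.
\end{enumerate}

\emph{The limit is a solution.} By (a), on every bounded time interval $F^n$
converges to some $F\ge0$ in $L^1$, uniformly in $t$. The boundary fluxes
converge in $L^1$. The products $BF^nF^n_*$ form a Cauchy sequence in
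$L^1(dtdxdvdv_*d\sigma)$, so they converge to $BFF_*$. Hence $F$ is a global
solution and conserves mass.

By (b) and Fatou's lemma, its datum satisfies
$H(F_0)+\|\la v\ra^s(F_0-\mu)\|_{L^1}\le3\sum h_n=h$. By the form of the data
and (d), $F_0^n\to F_0$ almost everywhere and $F_0^n\le2F_0$. Dominated
convergence gives $H(F_0^n)\to H(F_0)$. The inequality \eqref{Hthm} for $F^n$
then passes to the limit by Fatou's lemma.

\emph{The lower bound.} Let $t\in[T_{n-1},T_n]$. By (i) for $F^n$, and by (a)
for the later steps,
\[
\int_{U_n/2\le|v|\le3U_n}F(t)\,|v|^s\,dxdv
\ge\frac34h_n-(3U_n)^s\sum_{l>n}\|F^l(t)-F^{l-1}(t)\|_{L^1}\ge\frac{h_n}2 .
\]
With (c), this gives
\[
\|\la v\ra^s(F(t)-\mu)\|_{L^1}\ge\frac{h_n}2-\frac{h_n}{16}\ge\omega(t).
\]
If $s=2$, then \eqref{Hlow} with $c=1/4$ and (c) give
\[
H(F(t))\ge\frac{h_n}8-\frac{h_n}{16}\ge\omega(t).
\]
The intervals $[T_{n-1},T_n]$ cover $[T_0,\infty)$, which proves the theorem.
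\end{proof}

\end{document}
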